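\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}\newcommand{\F}{\mathbf F}\newcommand{\G}{\mathbf G}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title{Global well-posedness of the periodic modified KP-I equation in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the modified KP-I equation
\[\partial_tu+\partial_x^3u-\partial_x^{-1}\partial_y^2u+\beta\,\partial_x(u^3)=0,\qquad (t,x,y)\in\R\times\T^2 .\]
In the defocusing case $\beta<0$, we show that smooth solutions of any size are global, and that their flow extends continuously to the energy space $\{\partial_xu\in L^2,\ \partial_x^{-1}\partial_yu\in L^2\}$. In the focusing case the same holds locally in time, and globally for data of small energy norm.
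\end{abstract}

\section{Introduction}

The KP-I equation
\begin{equation}\label{kp}
\partial_tu+\partial_x^3u-\partial_x^{-1}\partial_y^2u+u\partial_xu=0
\end{equation}
describes long waves with weak transverse variations \cite{KP}. It cannot be solved by Picard iteration in the usual Sobolev spaces \cite{MST}. Ionescu, Kenig and Tataru \cite{IKT} reached the energy space on $\R^2$ by using Fourier restriction norms on time intervals that shrink with the frequency. On $\T^2$, Ionescu and Kenig \cite{IK} obtained global solutions in the second energy space by means of a higher conservation law. Zhang \cite{Zhang} then treated a Besov subspace of the energy space, and the energy space itself was reached very recently by Bozgan and Radu \cite{BR}.

With a cubic nonlinearity one obtains the modified KP-I equation, a model for sound waves in antiferromagnets \cite{TF}. We consider it in the form
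\begin{equation}\label{mkp}
\partial_tu+\partial_x^3u-\partial_x^{-1}\partial_y^2u+\partial_xf(u)=0,\qquad f(u)=\alpha u^2+\beta u^3,
\end{equation}
for real $u$ on $\R\times\T^2$, with $\alpha,\beta\in\R$. The operator $\partial_x^{-1}$ requires the $x$-mean of $u$ to be a constant $c$. Subtracting $c$ and passing to a moving frame only changes $\alpha$ into $\alpha+3\beta c$. We therefore keep the quadratic term and assume that $c=0$.

Smooth solutions conserve
\[
\mathcal M(u)=\int_{\T^2}u^2,\qquad
\mathcal E(u)=\frac12\|u\|_{\E}^2-\int_{\T^2}\Big(\frac\alpha3u^3+\frac\beta4u^4\Big),
\]
where
\[\|u\|_\E^2=\|\partial_xu\|_{L^2}^2+\|\partial_x^{-1}\partial_yu\|_{L^2}^2 .\]
The energy space $\E$ consists of the real functions with zero $x$-mean for which this norm is finite. We put $\E^\infty=\E\cap C^\infty(\T^2)$. We also use one weaker and one stronger norm,
\[
\|v\|_{-1/2}=\big\||D_x|^{-1/2}v\big\|_{L^2},\qquad
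\|u\|_{\mathbf Z}=\big\|(\partial_x^3-\partial_x^{-1}\partial_y^2)u\big\|_{-1/2}.
\]

Much less is known about \eqref{mkp} with $\beta\ne0$ than about \eqref{kp}. Local solutions for regular data were constructed by I\'orio and Nunes \cite{IN}. On $\R^2$, Kenig and Ziesler \cite{KZ} lowered the required regularity, and Liu \cite{Liu} showed that focusing solutions can blow up. On $\T^2$, Bozgan \cite{Bozgan} proved local well-posedness for small data in $H^s$, $s>19/8$. These results are well above the level of $\mathcal E$, and no higher conservation law is known. To our knowledge, it was open whether smooth periodic solutions are global, even for small data or with the defocusing sign. We prove the following.

\begin{theorem}\label{main}
Let $\beta<0$ and $\alpha\in\R$.
\begin{itemize}
\item[(a)] Each $u_0\in\E^\infty$ gives rise to a unique global smooth solution of \eqref{mkp}. If $\|u_0\|_\E\le R$, then
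\begin{equation}\label{growth}
\|u(t)\|_{\mathbf Z}\le C_Re^{C_R|t|}\big(1+\|u_0\|_{\mathbf Z}\big).
\end{equation}
\item[(b)] For every $T>0$, the map $u_0\mapsto u$ has a unique continuous extension $\E\to C([-T,T],\E)$. The resulting functions solve \eqref{mkp} in the sense of distributions and conserve $\mathcal M$ and $\mathcal E$. For data of norm at most $R$,
\begin{equation}\label{lip}
\|u(t)-u'(t)\|_{-1/2}\le C_Re^{C_R|t|}\|u_0-u_0'\|_{-1/2}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{theorem}\label{local}
Let $\alpha,\beta\in\R$. For each $R>0$ there is $T>0$ such that the conclusions of Theorem~\ref{main} hold on $[-T,T]$ for data in the ball $\|u_0\|_\E\le R$. If $R$ is small, $T$ is arbitrary. A smooth solution can break down in finite time only if its $\E$ norm is unbounded.
\end{theorem}

For rough data, uniqueness refers to the continuous extension. We make no claim about other weak solutions.

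Both theorems follow from one estimate for the linearized equation in the norm $\|\cdot\|_{-1/2}$, with constants depending only on the energy norm of $u$. Applied to a difference of solutions it gives \eqref{lip}, and applied to $\partial_tu$ it gives \eqref{growth}. The norm $\|\cdot\|_{-1/2}$ is attached to the symplectic form; Ifrim and Tataru \cite{IT} worked at the same level for the linearized Benjamin--Ono equation. Its advantage is that the low frequencies of the potential $f'(u)$ drop out of the energy identity. Gaining regularity through $\partial_tu$ is a classical device, see \cite{Kato}.

The potential is now a product of two functions which need not be bounded. The hardest interaction consists of three nearly resonant waves and a fourth one of lower frequency $B$. Estimating the fourth wave in $L^\infty$ loses $B^{1/2}$, so the three-wave estimates for \eqref{kp} do not suffice. We replace them by the four-wave estimate of Lemma~\ref{four}.

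We use the short-time method of \cite{IKT}, together with two ideas from \cite{BR}. The first is to sum over frequencies before taking the supremum in time, so that the conserved energy controls the short-time norms. The second is to pass from a weak Lipschitz bound to continuity in $\E$ through the conservation of $\mathcal E$.

The spaces are defined in Section~\ref{s2}, and the counting arguments are in Section~\ref{s3}. They lead to the energy estimate of Section~\ref{s4} and the trilinear estimate of Section~\ref{s5}. The theorems are proved in Section~\ref{s6}.

\paragraph{Notations.}
We give $\T^2=(\R/2\pi\Z)^2$ its normalized measure. Implicit constants may depend on $\alpha,\beta$. For $k=(\xi,\eta)\in\Z^2$ with $\xi\neq0$, set
\[s=\eta/\xi,\qquad w=(\xi^2+s^2)^{1/2},\qquad \omega(k)=\xi^3+\eta^2/\xi=\xi w^2 .\]
We write $\xi_i,\eta_i,s_i,\omega_i$ for the quantities attached to $k_i$. The free group is $U(t)=e^{it\omega(D)}$, and $\|u\|_\E=\|w\hat u\|_{\ell^2}$. A \emph{column} is a set of frequencies with a fixed $\xi$.

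The letters $B,D,M,N,Q,S,W$ denote dyadic integers. The projector $P_N$ restricts to $N\le|\xi|<2N$. For $W\ge N$, the projector $P_{N,W}$ restricts further to $W\le w<2W$. The functions to which we apply them have zero $x$-mean, except that we also allow constants. For these we put $\omega(0)=0$ and include the mode $k=0$ in $P_1$ and $P_{1,1}$. Finally, $v_+$ is the part of $v$ with $\xi>0$.

\section{Function spaces and first properties}\label{s2}

\subsection{Definitions}
Let $I$ be a bounded open interval, $0<\gamma<1$, and $\tilde v(t)=U(-t)v(t)$. We set
\begin{gather*}
\|v\|_I^2=\frac1{|I|}\int_I\|v(t)\|_{L^2}^2\,dt,\\
\|v\|_{X^\gamma(I)}^2=\|v\|_I^2+|I|^{2\gamma-1}\iint_{I\times I}\frac{\|\tilde v(t)-\tilde v(t')\|_{L^2}^2}{|t-t'|^{1+2\gamma}}\,dt\,dt' .
\end{gather*}
This is the $H^\gamma$ norm of $\tilde v$ after $I$ is rescaled to unit length. We fix $b=11/20$ and write $X=X^b$ and $X'=X^{1-b}$. Forcing terms are measured by
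\[\|F\|_{\mathcal N(I)}=\sup\Big\{\Big|\int_I\int_{\T^2}Fz\Big|:\ \|z\|_{X'(I)}\le1\Big\}.\]

We use the weight
\begin{equation}\label{m}
m(N,W)=\min\big(W,N^{1/2}W^{3/4}\big),\qquad m(N,W)\ge N^{1/4}W^{3/4}\quad(W\ge N).
\end{equation}
Given $A\ge1$, define
\begin{align*}
c_N[v](t)&=\sup_I\,N^{-1/2}\|P_Nv\|_{X(I)},\\
e_N[g](t)&=\sup_I\,\sup_{W\ge N}\,m(N,W)\|P_{N,W}g\|_{X(I)},
\end{align*}
where $I$ ranges over the intervals with $t\in I$ and $|I|\le(AN)^{-1}$. The main norms are
\[\|v\|_{\F_A}=\sup_{t\in\R}\|c_N[v](t)\|_{\ell^2_N},\qquad \|g\|_{\G_A}=\sup_{t\in\R}\|e_N[g](t)\|_{\ell^2_N}.\]
They are nonincreasing in $A$, and $\|1\|_{\G_A}=1$. Spatial Fourier projections do not increase any of the above norms. Complex conjugation preserves them, because $\omega$ is odd.

\subsection{Basic properties}
We rescale the standard extension and embedding theorems for $H^\gamma(0,1)$. Let $K=1/|I|$. Each $v\in X^\gamma(I)$ has an extension to $\R$, with the same spatial frequencies, of the form
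\begin{equation}\label{ext}
v(t)=\int_\R e^{i\sigma t}U(t)v_\sigma\,d\sigma,\qquad
K\int_\R\langle\sigma/K\rangle^{2\gamma}\|v_\sigma\|_{L^2}^2\,d\sigma\lesssim\|v\|_{X^\gamma(I)}^2 .
\end{equation}
Conversely, the left side of this inequality controls $\|v\|^2_{X^\gamma(I)}$. Since $b>1/2$,
\begin{equation}\label{emb}
\int_\R\|v_\sigma\|_{L^2}\,d\sigma+\sup_{t\in I}\|v(t)\|_{L^2}+\sup_{I'\subset I}\|v\|_{X(I')}\lesssim\|v\|_{X(I)} .
\end{equation}
The definition gives $\|v\|_{X'(I)}\le\|v\|_{X(I)}$ and, for a partition of $I$ into intervals $I'$,
\begin{equation}\label{part}
\sum_{I'}|I'|\,\|z\|_{X'(I')}^2\le|I|\,\|z\|_{X'(I)}^2 .
\end{equation}

Let $q(k)=|\xi|^{1/3}w^{2/3}$ and $q(0)=1$. Then
\begin{equation}\label{col}
q(k)\ge|\xi|,\qquad \sum_\eta q(\xi,\eta)^{-2}\sim|\xi|^{2/3}\sum_\eta(\xi^2+|\eta|)^{-4/3}\lesssim1 .
\end{equation}
Summing over $W$ with \eqref{m}, we get, for $t\in I$ and $|I|\le(AN)^{-1}$,
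\begin{equation}\label{G}
\|P_Ng\|_{X(I)}\lesssim N^{-1}e_N[g](t),\qquad \|q(D)P_{\le N}g\|_{X(I)}\lesssim\|g\|_{\G_A}.
\end{equation}

\subsection{Linear estimate}
\begin{lemma}\label{lin}
If $\tilde v:I\to L^2$ is Lipschitz and $t_0\in I$, then
\[\|v\|_{X(I)}\lesssim\|v(t_0)\|_{L^2}+\|(\partial_t-i\omega(D))v\|_{\mathcal N(I)}.\]
\end{lemma}
\begin{proof}
Rescale $\tilde v$ so that $I=(0,1)$, and extend it by constants. Let $F$ be its derivative. By duality, the $\mathcal N(I)$ norm controls $\|F\|_{H^{b-1}(\R,L^2)}$ and $\sup_{|\sigma|\le1}\|\hat F(\sigma)\|_{L^2}$. As $2b-2>-1$, it controls $\||\sigma|^{b-1}\hat F\|_{L^2}$, which is the $\dot H^b$ seminorm of $\tilde v$. This seminorm also bounds $\|\tilde v(t)-\tilde v(t_0)\|_{L^2}$ on $I$.
\end{proof}

\section{Dyadic estimates}\label{s3}

Let $k=k_1+k_2$ with $\xi\xi_1\xi_2\ne0$. Then $s=(\xi_1s_1+\xi_2s_2)/\xi$, and the resonance function is
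\begin{equation}\label{res}
\begin{split}
\Omega(k_1,k_2)=\omega_1+\omega_2-\omega(k)&=\frac{\xi_1\xi_2}{\xi}\big((s_1-s_2)^2-3\xi^2\big)\\
&=\frac{\xi\xi_2}{\xi_1}\big((s-s_2)^2-3\xi_1^2\big).
\end{split}
\end{equation}
As in \cite{ST} and \cite[Lemmas 3.3 and 3.4]{Robert}, we count the points of a column either by monotonicity or by viewing $\Omega$ as a parabola. The first method gives the following fact.

\begin{itemize}
\item[(T)] Fix $\xi_1$, $\xi_2$ and $\eta_1\pm\eta_2$. There are $O(1+L/d)$ pairs $(k_1,k_2)$ such that $|s_1-s_2|\ge d$ and $\omega_1\pm\omega_2$ lies in a given interval of length $L$.
\end{itemize}
Indeed, the derivative of $\omega_1\pm\omega_2$ in $\eta_1$ is the affine function $2(s_1-s_2)$. The second method shows that only one column can be unusually crowded.

\begin{lemma}\label{count}
Fix $k$ with $\xi\ge2$, and fix $\tau\in\R$ and $L\ge1$. For $1\le j\le\xi/2$, let $n_j$ be the number of $k_2=(j,\eta_2)$ with $|\Omega(k-k_2,k_2)-\tau|\le L$. Then $n_j\lesssim(Lj)^{1/2}$. Moreover, there is $j_0$ such that
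\[\sum_{j\le r,\ j\ne j_0}n_j\lesssim r(1+L/\xi)\qquad\text{for all }1\le r\le\xi/2 .\]
\end{lemma}
\begin{proof}
Put $c=j(\xi-j)/\xi\le j$, $y=\eta_2-j\eta/\xi$ and $p_j=3\xi j(\xi-j)+\tau+L$. By \eqref{res}, the condition reads $p_j-2L\le y^2/c\le p_j$. Hence $n_j=0$ if $p_j<0$, and otherwise
\[n_j\lesssim1+\min\big((Lj)^{1/2},\,L(j/p_j)^{1/2}\big).\]
Let $j_0$ be the first index with $p_{j_0}\ge0$; if there is none, we are done. For $j>j_0$,
\[p_j\ge p_j-p_{j_0}\ge3\xi(j-j_0)(\xi/2-j_0).\]
Therefore, if $r>j_0$,
\[\sum_{j_0<j\le r}L\Big(\frac j{p_j}\Big)^{1/2}\lesssim L\Big(\frac r\xi\Big)^{1/2}\Big(\frac{r-j_0}{\xi/2-j_0}\Big)^{1/2}\lesssim\frac{Lr}\xi .\qedhere\]
\end{proof}

\begin{proposition}\label{bil}
Let $|I|=(aN)^{-1}$ with $a\gtrsim1$, and let $h$ have frequencies $|\xi|\sim N$. All norms below are taken on $I$.

If $g$ has frequencies $|\xi|\sim M\lesssim N$, then
\begin{align}
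\|gh\|_I&\lesssim a^{1/2}(NM)^{1/4}\|g\|_X\|h\|_X,\label{b1}\\
\|gh\|_I&\lesssim a^{7/16}N^{1/4}M^{3/8}\min\big(\|g\|_X\|h\|_{X'},\,\|g\|_{X'}\|h\|_X\big).\label{b2}
\end{align}
If $g$ has frequencies $|\xi|\lesssim N$, then
\begin{equation}\label{b3}
\|gh\|_I\lesssim a^{1/4}\|q(D)g\|_X\|h\|_{X'} .
\end{equation}
If $g=P_{B,S}g$ and $h=P_{N,W}h$, with $B\ll N\ll W$ and $S\ll W$, then
\begin{equation}\label{b4}
\|gh\|_I\lesssim a^{1/2}(1+BS/W)^{1/2}\|g\|_X\|h\|_X .
\end{equation}
\end{proposition}
\begin{proof}
The mode $k=0$ is handled by \eqref{emb}. Splitting according to the sign of $\xi$ and using $|gh|=|g\bar h|$, we may assume that both factors have $\xi>0$.

Let $\nu(L)$ be the supremum over $(k,\tau)$ of the number of decompositions $k=k_1+k_2$ with $|\Omega-\tau|\le L$, where $k_1$ is a frequency of $h$ and $k_2$ a frequency of $g$. For \eqref{b3}, each decomposition is counted with weight $q(k_2)^{-2}$. By \eqref{ext} and \eqref{emb}, the factor measured in $X$ is a superposition of modulated free waves. We extend the other factor, measured in $X^\gamma$, by \eqref{ext}. Plancherel's theorem and the Cauchy--Schwarz inequality then bound the square of the constant in each estimate by
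\[\sum_{l\ge0}2^{-2\gamma l}\nu(2^laN).\]
Here $2\gamma=11/10$ or $9/10$. Put $\lambda=L/N\gtrsim1$.

Lemma~\ref{count}, applied to the smaller of $\xi_1,\xi_2$, gives
\[\nu(L)\lesssim M\lambda+(LM)^{1/2}\lesssim(NM)^{1/2}\lambda,\qquad \nu(L)\lesssim M(NM)^{1/2}\lambda^{1/2}.\]
The first bound proves \eqref{b1}. Together they give $\nu(L)\lesssim N^{1/2}M^{3/4}\lambda^{7/8}$, which proves \eqref{b2}.

For \eqref{b3} we use \eqref{col}. The column $j_0$ contributes $O(1)$. The other columns with $\xi_2\sim B$ and $\xi_2\le\xi/2$ contribute $O(\min(\lambda/B,B))$. Those with $\xi_2>\xi/2$ contribute $O(\min(\lambda/N,N))$. Summing over $B$ gives $\nu(L)\lesssim\lambda^{1/2}$.

For \eqref{b4}, we have $|s|\sim|s_1-s_2|\sim W$, and by \eqref{res}
\[\Omega=\frac{\xi\xi_2}{\xi-\xi_2}s^2-3\xi\xi_2(\xi-\xi_2)+O(BSW).\]
The main term has $\xi_2$-derivative at least $s^2-3\xi^2\gtrsim W^2$. So only $O(1+BS/W+L/W^2)$ columns occur. By (T), each contributes $O(\min(1+L/W,BS))$ points. Hence $\nu(L)\lesssim(1+L/W)(1+BS/W)\lesssim\lambda(1+BS/W)$.
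\end{proof}

\begin{corollary}\label{far}
Let $|I|=(aQ)^{-1}$ with $a\ge A$. Let $g'$ have frequencies $|\xi|<2Q$, and let $h_i$ have frequencies $|\xi|\sim N_i\lesssim Q$. Then
\begin{multline*}
\frac1{|I|}\int_I\Big|\int_{\T^2}P_Qg\cdot g'h_1h_2\Big|\,dt\\
\lesssim a^{7/8}Q^{-3/4}\min(N_1,N_2)^{3/8}\|g\|_{\G_A}\|g'\|_{\G_A}\|h_1\|_{X'(I)}\|h_2\|_{X'(I)}.
\end{multline*}
\end{corollary}
\begin{proof}
Assume $N_1\le N_2$. Estimate $P_Qg\cdot h_1$ by \eqref{b2} and \eqref{G}. If $N_2\sim Q$, estimate $g'h_2$ by \eqref{b3}. If $N_2\ll Q$, only the frequencies $|\xi|\sim Q$ of $g'$ contribute, and we use \eqref{b2} again, with $Q^{-3/4}N_2^{3/8}\le1$.
\end{proof}

We now come to the four-wave estimate. Its last step is a discrete nonlinear Loomis--Whitney inequality, in the spirit of \cite{BHT,KS}. The two relations \eqref{two} below are perturbations of the coordinates $s\pm\sqrt3\,\xi$ used for \eqref{kp} in \cite{IKT,Zhang,BR}.

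\begin{lemma}\label{four}
There is $\varepsilon>0$ with the following property. Assume that
\[B\le S\le D,\qquad M\le N\le D,\qquad BD^2\le\varepsilon N^2M,\qquad|\tau|\le5\varepsilon N^2M .\]
Let $p\in\Z$ with $|p|<2B$, and put $H=BS$. Let $\mathcal Q$ be the set of quadruples with $k_1+k_2=k_3+k_4$ and
\begin{gather*}
\xi_1\in[N,2N),\quad\xi_2\in[M,2M),\quad\xi_4=p,\quad|s_3|\le2D,\quad|s_4|\le2S,\\
|\omega_1+\omega_2-\omega_3-\omega_4-\tau|\le N,
\end{gather*}
where we require $k_4=0$ if $p=0$. Then, for $f_i\ge0$,
\[\sum_{\mathcal Q}\prod_{i=1}^4f_i(k_i)\lesssim\min\Big(\frac NM,H\Big)^{1/2}\Big(\frac DN\Big)^{1/2}\Big(1+\frac{HD}{NM}\Big)^{1/2}\prod_{i=1}^4\|f_i\|_{\ell^2}.\]
\end{lemma}
\begin{proof}
The hypotheses imply $B\le\varepsilon M$, $BD\le\varepsilon NM$ and $HD\le\varepsilon N^2M$.

\smallskip\noindent\textbf{Step 1: the slopes.}
Let $k=k_1+k_2$ and $\sigma=\Omega(k_1,k_2)$. On $\mathcal Q$ we have $|s|\lesssim D$, $|\eta_4|\lesssim H$ and $|\omega_4|\lesssim HD$. Expanding $\omega(k-k_4)$ gives
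\begin{equation}\label{sigma}
\sigma=\sigma_0(\xi,s)+O(HD),\qquad\sigma_0(\xi,s)=\tau+(\xi-p)^3-\xi^3+\frac{p\,\xi s^2}{\xi-p}.
\end{equation}
For $N\le\xi\le4N$ and $|s|\lesssim D$,
\begin{equation}\label{sigma0}
|\sigma_0|\lesssim\varepsilon N^2M,\qquad|\nabla\sigma_0|\lesssim BD+B^2D^2/N^2\lesssim BD\le\varepsilon NM .
\end{equation}
Thus $|\sigma|\lesssim\varepsilon N^2M$, and \eqref{res} gives $|s_1-s_2|\sim|s-s_2|\sim N$ and $|s-s_1|\sim M$. Also $s_3-s=(ps-\eta_4)/(\xi-p)=O(\varepsilon M)$. Hence
\begin{equation}\label{slopes}
|s_1-s_2|\sim|s_3-s_2|\sim N,\qquad|s_1-s_3|\sim M .
\end{equation}
By the symmetry $\eta\mapsto-\eta$, we may restrict $\mathcal Q$ to $s_1>s_2$. Then $s_1>s>s_2$.

\smallskip\noindent\textbf{Step 2: fixed columns.}
We claim that, when all the $\xi_i$ are fixed, the sum is $O(\Theta\prod\|f_i\|_{\ell^2})$ with $\Theta=\min(N/M,H)^{1/2}$.

Group the quadruples according to $\eta_1+\eta_2$ and the integer part of $(\omega_1+\omega_2)/N$. Each pair $(k_1,k_2)$ or $(k_3,k_4)$ occurs in $O(1)$ groups. Suppose that each group involves at most $n$ pairs $(k_1,k_2)$ and $n'$ pairs $(k_3,k_4)$. Then Cauchy--Schwarz bounds the sum by $C(nn')^{1/2}\prod\|f_i\|_{\ell^2}$.

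By (T) and \eqref{slopes}, $n\lesssim1$. Trivially $n'\lesssim H$, which gives the bound $H^{1/2}$. If $p=0$, or on the part where $|s_3-s_4|\gtrsim N$, we have $n'\lesssim1$. On the remaining part, $|s_2-s_4|\gtrsim N$ by \eqref{slopes}. There we group according to $\eta_1-\eta_3$ and the integer part of $(\omega_1-\omega_3)/N$. By (T), each group involves $O(N/M)$ pairs $(k_1,k_3)$ and $O(1)$ pairs $(k_2,k_4)$. This proves the claim.

\smallskip\noindent\textbf{Step 3: summation over blocks.}
Cut each column into blocks of $H$ consecutive points, and let $F_i(\theta)$ be the $\ell^2$ norm of $f_i$ on the block $\theta$. Let $\mathcal T$ be the set of triples $(\theta_1,\theta_2,\theta_3)$ for which some quadruple of $\mathcal Q$ has $k_i\in\theta_i$, $i=1,2,3$. By Step 2, our sum is bounded by
\[C\,\Theta\,\|f_4\|_{\ell^2}\sum_{\mathcal T}F_1(\theta_1)F_2(\theta_2)F_3(\theta_3).\]
In $\mathcal T$, any two blocks leave $O(1)$ choices for the third. Let $\mathcal T_i(\theta_3)$ be the set of $\theta_i$ that occur together with $\theta_3$. Two applications of Cauchy--Schwarz give
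\begin{align*}
\Big(\sum_{\mathcal T}F_1F_2F_3\Big)^2&\lesssim\|F_3\|_{\ell^2}^2\sum_{\theta_3}\ \sum_{\theta_1\in\mathcal T_1(\theta_3)}F_1(\theta_1)^2\sum_{\theta_2\in\mathcal T_2(\theta_3)}F_2(\theta_2)^2\\
&\le n_*\prod_{i=1}^3\|F_i\|_{\ell^2}^2,
\end{align*}
where
\[n_*=\sup_{\theta_1,\theta_2}\#\{\theta_3:\ \theta_1\in\mathcal T_1(\theta_3),\ \theta_2\in\mathcal T_2(\theta_3)\}.\]
It remains to prove that $n_*\lesssim(D/N)\big(1+HD/(NM)\big)$.

Fix $\theta_1,\theta_2$. This fixes $\xi_1,\xi_2$, and it fixes numbers $a_1,a_2$ with $s_1=a_1+O(H/N)$ on $\theta_1$ and $s_2=a_2+O(H/M)$ on $\theta_2$. By \eqref{res}, a quadruple with $k_i\in\theta_i$ satisfies
\[|s-s_i|=h_i(\xi,\sigma):=\Big(3(\xi-\xi_i)^2+\frac{\sigma(\xi-\xi_i)}{\xi\xi_i}\Big)^{1/2},\qquad i=1,2 .\]
Consider the rectangle where $\xi-\xi_1\in[M,2M)$, $\xi-\xi_2\in[N,2N)$ and $|\sigma|\lesssim\varepsilon N^2M$. On it, $h_i=\sqrt3(\xi-\xi_i)(1+O(\varepsilon))$ and $\partial_\xi(h_i^2)=6(\xi-\xi_i)+\sigma/\xi^2$. Therefore
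\begin{equation}\label{dh}
\partial_\xi h_i=\sqrt3+O(\varepsilon),\qquad|\partial_\sigma h_1|\lesssim N^{-2},\qquad|\partial_\sigma h_2|\lesssim(NM)^{-1}.
\end{equation}

Each block $\theta_3$ being counted comes with two quadruples, one through $\theta_1$ and one through $\theta_2$. They have the same $\xi$, and their values of $s$ differ by $O(H/N)$. By \eqref{sigma}, \eqref{sigma0} and \eqref{dh}, the pair $(\xi,s)$ of the first quadruple satisfies
\begin{equation}\label{two}
\begin{aligned}
s+h_1(\xi,\sigma_0(\xi,s))&=a_1+O\big(HD/N^2\big),\\
s-h_2(\xi,\sigma_0(\xi,s))&=a_2+O\big(HD/(NM)\big).
\end{aligned}
\end{equation}
The gradients of the left sides in $(\xi,s)$ are $(\pm\sqrt3,1)+O(\varepsilon)$. For small $\varepsilon$, the two relations confine $\xi$ to an interval of length $O(HD/(NM))$. For each $\xi$, the first relation confines $\eta=\xi s$ to an interval of length $O(HD/N)$. Since $\eta_3=\eta+O(H)$, this leaves $O(D/N)$ blocks $\theta_3$.
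\end{proof}

Fix $\psi\in C_c^\infty(-1,1)$ with $\psi\ge0$ and $\sum_{l\in\Z}\psi(\cdot-l)=1$. Let $\psi_I$ be its affine copy on $I$. The next statement collects the bounds needed for the energy estimate.

\begin{proposition}\label{quad}
Let $B\le Q$, $M\le N<4Q$, $|I|=(4AQ)^{-1}$ and $t\in I$. Then
\begin{multline*}
\frac1{|I|}\Big|\iint\psi_I\,P_Qg\,P_Bg'\,P_Nv_+\,P_Mv_+\Big|\\
\lesssim_A\kappa\; e_Q[g](t)\,e_B[g'](t)\,c_N[v](t)\,c_M[v](t),
\end{multline*}
where, for a small absolute constant $\varepsilon_0$,
\[
\kappa=\begin{cases}
(NM/Q^2)^{3/4}\,\one_{B\ge Q/2}&\text{if }Q>16N,\\
(M/B)^{3/4}&\text{if }Q\le16N,\ B\ge\varepsilon_0M,\\
(B/M)^{1/16}+(M/N)^{1/8}B^{-1/4}&\text{if }Q\le16N,\ B<\varepsilon_0M .
\end{cases}
\]
\end{proposition}
\begin{proof}
Constants in this proof may depend on $A$. If $Q>16N$, the integral vanishes unless $B\ge Q/2$. We then pair each of $g,g'$ with one copy of $v_+$ and use \eqref{b1} and \eqref{G}.

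Now let $Q\le16N$, so that $Q\sim N$. Decompose further into $P_{Q,W}g$ and $P_{B,S}g'$. Suppose that the corresponding average is at most $\Gamma$ times the product of the four $X(I)$ norms. Its contribution to $\kappa$ is then
\begin{equation}\label{contr}
\frac{\Gamma\,(NM)^{1/2}}{m(Q,W)\,m(B,S)}\lesssim\frac\Gamma B\Big(\frac MN\Big)^{1/2}\Big(\frac NW\Big)^{3/4}\Big(\frac BS\Big)^{3/4}.
\end{equation}
Applying \eqref{b1} to the pair $g,g'$ and to the pair of $v_+$'s gives $\Gamma\lesssim N^{1/2}(MB)^{1/4}$. So \eqref{contr} is always bounded by
\begin{equation}\label{crude}
(M/B)^{3/4}(N/W)^{3/4}(B/S)^{3/4}.
\end{equation}
This settles the range $B\ge\varepsilon_0M$. From now on $B<\varepsilon_0M$, with $\varepsilon_0\ll\varepsilon$. Put
\[D=\max(N,W,S),\qquad D_0=N(\varepsilon M/B)^{1/2}\gg N .\]

\smallskip\noindent\textbf{Case A: $D>D_0$.}
The terms with $S\gtrsim W$ have $S\gtrsim D_0$. By \eqref{crude}, they sum to $O((M/D_0)^{3/4})=O((B/M)^{3/8})$.

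If $S\ll W$, then $W>D_0$, and \eqref{b1} and \eqref{b4} give $\Gamma\lesssim(NM)^{1/4}(1+BS/W)^{1/2}$. We have
\[\sum_S\frac{(1+BS/W)^{1/2}}{m(B,S)}\lesssim B^{-1}+N^{-1/2}.\]
Since $B/M\ge1/N$, we also have
\[\sum_{W>D_0}\frac1{m(Q,W)}\lesssim\frac1{D_0}+\frac1{N^{1/2}D_0^{3/4}}\lesssim\frac1N\Big(\frac BM\Big)^{1/2}.\]
So the left side of \eqref{contr} sums to $O\big((M/N)^{1/4}(B^{-1/2}+(B/N)^{1/2})\big)$, which is acceptable.

\smallskip\noindent\textbf{Case B: $D\le D_0$.}
Extend the four factors by \eqref{ext}, and split each of them at $|\sigma|=L_0:=\varepsilon N^2M$. The part $|\sigma|>L_0$ has $\|\cdot\|_I$ norm at most $C(NM)^{-1/2}$ times the $X(I)$ norm of the factor.

Suppose first that one factor is such a part. We place it in $L^2_t$. We place the factor $g'$ in $L^\infty_{x,y}$, which costs $BS^{1/2}$ by Bernstein's inequality. Among the factors $g,v_+,v_+$ we choose two other than the one placed in $L^2_t$, and estimate their product by \eqref{b1}, which costs $N^{1/2}$. The remaining factor goes in $L^\infty_t$. Thus
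\begin{equation}\label{highmod}
\Gamma\lesssim M^{-1/2}BS^{1/2},
\end{equation}
and \eqref{contr} sums to $O((B/N)^{1/2})$.

If all four factors have $|\sigma|\le L_0$, we may assume by \eqref{emb} that they are modulated free waves. Let $k_1,k_2$ be the frequencies of $P_Nv_+,P_Mv_+$, and $-k_3,-k_4$ those of $g,g'$. The time average is then
\[O\big(\langle(\omega_1+\omega_2-\omega_3-\omega_4-\tau_0)/N\rangle^{-10}\big)\quad\text{for some }|\tau_0|\le4L_0 .\]
We decompose according to the values $\tau=\tau_0+lN$, $l\in\Z$. For $|l|N>L_0$ we estimate $\hat g$ and $\hat g'$ in $\ell^1$. Since $W\le N^{3/2}$, this gives $\Gamma\lesssim(NM)^{-9}N^2BS^{1/2}$, which is better than \eqref{highmod}. For $|l|N\le L_0$ we apply Lemma~\ref{four} and sum over $p$ by Cauchy--Schwarz. This gives
\[\Gamma\lesssim B^{1/2}\Theta\Big(\frac DN\Big)^{1/2}+B^{1/2}\Theta\,\frac DN\Big(\frac{BS}M\Big)^{1/2},\qquad\Theta=\min\Big(\frac NM,BS\Big)^{1/2}.\]
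Note that $D/N\lesssim(W/N)(S/B)$ and $D/N\le(M/B)^{1/2}$.

In the first term we use $\Theta\le(N/M)^{3/8}(BS)^{1/8}$. Then \eqref{contr} is bounded by
\[(M/N)^{1/8}B^{-1/4}(N/W)^{1/4}(B/S)^{1/8}.\]
In the second term we use $\Theta\le(N/M)^{1/2}$ and $D/N\lesssim(M/B)^{7/16}(WS/(NB))^{1/8}$. Then \eqref{contr} is bounded by
\[\Big(\frac BM\Big)^{1/2}\frac DN\Big(\frac NW\Big)^{3/4}\Big(\frac BS\Big)^{1/4}\lesssim\Big(\frac BM\Big)^{1/16}\Big(\frac NW\Big)^{5/8}\Big(\frac BS\Big)^{1/8}.\]
Both bounds can be summed over $W\ge Q$ and $S\ge B$.
\end{proof}

\section{Energy estimates}\label{s4}

Let $V$ be real, and let $v$ be a smooth real solution with zero $x$-mean of
\begin{equation}\label{lineq}
(\partial_t-i\omega(D))v=-\partial_x(Vv).
\end{equation}
Since $v=v_++\overline{v_+}$,
\begin{equation}\label{id}
\frac d{dt}\|v\|_{-1/2}^2=2\operatorname{Im}\int_{\T^2}Vv\,(\overline{v_+}-v_+)=-4\operatorname{Im}\int_{\T^2}Vv_+^2 .
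\end{equation}

\begin{proposition}\label{energy}
Let $g,g',v$ be smooth in space. For every bounded interval $J$ and every $Q_0\ge1$,
\[\Big|\int_J\int_{\T^2}gg'v_+^2\Big|\lesssim_A\big(Q_0^2|J|+Q_0^{-3/8}\big)\|g\|_{\G_A}\|g'\|_{\G_A}\|v\|_{\F_A}^2 .\]
\end{proposition}
\begin{proof}
Normalize the three norms to be $1$. By symmetry, it suffices to treat the terms $P_Qg\,P_Bg'\,P_Nv_+\,P_Mv_+$ with $M\le N$, summed over $B\le Q$ or over $B<Q$. Both copies of $v_+$ have positive frequencies, so only $N<4Q$ contributes.

By \eqref{emb}, \eqref{col} and \eqref{G}, the parts of $g,g'$ with $|\xi|<2Q$ are $O(Q^{1/2})$ in $L^\infty$. Hence the terms with $Q\le Q_0$ contribute $O(Q_0^2|J|)$.

For $Q>Q_0$, insert the partition of unity $\psi(8AQt-l)$, $l\in\Z$. Its intervals $I$ have length $(4AQ)^{-1}$. At most four of them meet $J$ without being contained in it. By Corollary~\ref{far}, these contribute at most
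\[C_A\sum_{Q>Q_0}\ \sum_{M\le N<4Q}Q^{-1}Q^{-3/4}M^{3/8}(NM)^{1/2}\lesssim_AQ_0^{-3/8}.\]

For $I\subset J$, we apply Proposition~\ref{quad} and integrate over $t\in I$. The total is at most
\[C_A\int_J\sum_{Q,B,N,M}\kappa\;e_Q[g]\,e_B[g']\,c_N[v]\,c_M[v]\,dt .\]
The integrand is $O(1)$. Indeed, for $Q>16N$ the sums over $M,N$ are geometric, and we use Cauchy--Schwarz in $B\sim Q$. For $Q\sim N$, Schur's test shows that $\kappa$, as a kernel in $(M,B)$, is bounded on $\ell^2$ uniformly in $N$. We then use Cauchy--Schwarz in $Q\sim N$.
\end{proof}

\section{Short-time trilinear estimates}\label{s5}

For $\Sigma\subset\Z$, let $P_\Sigma$ restrict to $\xi\in\Sigma$. Let $P_{\sim N}$ restrict to $N/4\le|\xi|<8N$.

\begin{proposition}\label{tri}
Let $|I|\le(AN)^{-1}$ and $\Sigma\subset\{N/2\le|\xi|\le4N\}$. Let $\Sigma^+$ be the set of integers within distance $N^{1/2}/8$ of $\Sigma$. Then, for any interval $J$,
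\begin{multline*}
\|\one_JP_\Sigma\partial_x(gg'v)\|_{\mathcal N(I)}\lesssim A^{-1/8}\|g\|_{\G_{2A}}\|g'\|_{\G_{2A}}\\
\times\Big(\sup_{I'}\|P_{\Sigma^+}v\|_{X(I')}+N^{-1/16}\sup_{I'}\|P_{\sim N}v\|_{X(I')}+N^{1/8}\|v\|_{\F_{2A}}\Big),
\end{multline*}
where $I'$ ranges over the subintervals of $I$ with $|I'|\le|I|/8$.
\end{proposition}
\begin{proof}
Write $|I|=(aN)^{-1}$, so that $a\ge A$, and normalize $g,g'$. Let $z$ have frequencies $\xi\in-\Sigma$, with $\|z\|_{X'(I)}\le1$. The derivative costs a factor $N$, and $N|I|=1/a$. So it suffices to bound
\[\frac1{|I|}\int_I\Big|\int_{\T^2}gg'vz\Big|\,dt\]
by $Ca^{7/8}$ times the bracket in the statement. We cut $I$ into equal subintervals $I'$. By \eqref{part}, the mean of $\|z\|_{X'(I')}$ over them is at most $1$.

Write $g=g_0+g_1+g_2$, with frequencies $|\xi|<N^{1/2}/16$, $N^{1/2}/16\le|\xi|<N/16$ and $|\xi|\ge N/16$ respectively. Decompose $g'$ in the same way.

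\smallskip\noindent\textbf{Case A: the term $g_0g_0'$.}
Only $P_{\Sigma^+}v$ contributes. Use eight subintervals, and apply \eqref{b3} and \eqref{G} to $g_0P_{\Sigma^+}v$ and to $g_0'z$. This gives the first term of the bracket.

\smallskip\noindent\textbf{Case B: the other terms without $g_2,g_2'$.}
Only $P_{\sim N}v$ contributes, and by symmetry we may assume that $g_1$ is present. Again use eight subintervals. Apply \eqref{b2} to each $P_Bg_1\cdot P_{\sim N}v$, and \eqref{b3} to the other pair. The second term of the bracket follows from
\[\sum_{B\gtrsim N^{1/2}}N^{1/4}B^{-5/8}\lesssim N^{-1/16}.\]

\smallskip\noindent\textbf{Case C: the remaining terms.}
Sort them according to the larger dyadic frequency $Q\gtrsim N$ of $g,g'$. Only the pieces $P_Mv$ with $M\lesssim Q$ contribute. Use $CQ/N$ subintervals, with $C$ a large power of $2$, so that $\|P_Mv\|_{X(I')}\le M^{1/2}\|v\|_{\F_{2A}}$. Corollary~\ref{far} gives the third term of the bracket, because
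\[\sum_{Q\gtrsim N}\sum_{M\lesssim Q}Q^{-3/4}N^{3/8}M^{1/2}\lesssim N^{1/8}.\qedhere\]
\end{proof}

A solution given on a compact interval $J$ will be extended to $\R$ by the free flow. The extension solves the same equation with the right side multiplied by $\one_J$. For two functions $u,u'$, put
\[V[u,u']=\alpha(u+u')+\beta(u^2+uu'+u'^2).\]
Then $f(u)-f(u')=V[u,u'](u-u')$ and $V[u,u]=f'(u)$. Moreover, $V[u,u']$ is a linear combination of products $gg'$ with $g,g'\in\{1,u,u'\}$.

\begin{proposition}\label{short}
For every $R\ge1$ there is $A=A(R)$ with the following properties. Let $u,u'$ be smooth solutions of \eqref{mkp} on a compact interval $J$, bounded by $R$ in $\E$.
\begin{itemize}
\item[(i)] We have $\|u\|_{\G_A}\lesssim R$.
\item[(ii)] If $v$ is a smooth solution of \eqref{lineq} with $V=V[u,u']$ on a compact interval $J'\subset J$, then $\|v\|_{\F_A}\lesssim\sup_{J'}\|v\|_{-1/2}$.
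\end{itemize}
\end{proposition}
\begin{proof}
All the norms below are finite, by smoothness. Fix $N$, $t$, and $I\ni t$ with $|I|\le(AN)^{-1}$. Let $\Sigma_0=\{N\le|\xi|<2N\}$ and $\Sigma_{j+1}=\Sigma_j^+$. Proposition~\ref{tri} applies to $\Sigma_j$ for $j\le n:=\lfloor4N^{1/2}\rfloor$. In both parts we will obtain inequalities of the form
\begin{equation}\label{iter}
a_j\le a_*+\delta a_{j+1}+\delta N^{-1/16}Y\quad(j<n),\qquad a_n\le a_*+\delta Y .
\end{equation}
If $\delta\le1/2$, they imply
\begin{equation}\label{iter2}
a_0\le2a_*+C\delta N^{-1/16}Y .
\end{equation}

(i) Let $Y=\|u\|_{\G_{2A}}$. For $\Lambda>0$, let $\Pi_\Lambda$ restrict to $|\xi|w=(\xi^4+\eta^2)^{1/2}\ge\Lambda$. Put
\[\mu(\Lambda)=\min\big(\Lambda/N,N^{-1/4}\Lambda^{3/4}\big),\qquad a_j=\sup_{\Lambda>0}\mu(\Lambda)\|P_{\Sigma_j}\Pi_\Lambda u\|_{X(I)}.\]
Since $\mu(NW)=m(N,W)$, we have $m(N,W)\|P_{N,W}u\|_{X(I)}\le a_0$ for every $W$.

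A sum of at most three frequencies with $|\xi|w<\Lambda/16$ has $|\xi|w<\Lambda$. Hence
\[\Pi_\Lambda\partial_xf(u)=\Pi_\Lambda\partial_x\big(V[u,u-\Pi_{\Lambda/16}u]\;\Pi_{\Lambda/16}u\big).\]
Summing a geometric series in $W$ in the definition of $\G_{2A}$, and using \eqref{m}, we find
\[\sup_{|I'|\le|I|/8}\|P_{\sim N}\Pi_\Lambda u\|_{X(I')}\lesssim\frac Y{\mu(\Lambda)},\qquad\|\Pi_\Lambda u\|_{\F_{2A}}\lesssim\Lambda^{-3/4}Y .\]
Also $\mu(\Lambda)\le16\mu(\Lambda/16)$ and $\mu(\Lambda)N^{1/8}\Lambda^{-3/4}\le N^{-1/8}$. Therefore Lemma~\ref{lin}, Proposition~\ref{tri} and \eqref{emb} give \eqref{iter}, with
\[a_*=C\|P_{\sim N}u(t)\|_\E,\qquad\delta=CA^{-1/8}(1+Y)^2 .\]
In \eqref{iter2}, take the supremum over $I$, then the $\ell^2$ norm in $N$, then the supremum over $t$. Provided $\delta\le1/2$, we get
\[\|u\|_{\G_A}\le C_1R+C_1\delta\|u\|_{\G_{2A}} .\]

On the other hand, $\|F\|_{\mathcal N(I)}\le|I|\,\|F\|_I$. So Lemma~\ref{lin} gives $\|u\|_{\G_A}\le C_1R+C_u/A$, after enlarging $C_1\ge1$ if necessary. Thus $\|u\|_{\G_A}\le2C_1R$ for all large $A$. By downward induction on dyadic $A$, this bound persists as long as $C_1CA^{-1/8}(1+2C_1R)^2\le1/2$. This condition involves only $R$, and (i) follows.

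(ii) Take $a_j=N^{-1/2}\|P_{\Sigma_j}v\|_{X(I)}$ and $Y=\|v\|_{\F_A}$. Lemma~\ref{lin}, Proposition~\ref{tri} and (i) give \eqref{iter}, with $a_*=C\|P_{\sim N}v(t)\|_{-1/2}$ and $\delta=CA^{-1/8}R^2$. As above, $Y\lesssim\sup_{J'}\|v\|_{-1/2}+\delta Y$. The last term is absorbed once $A(R)$ is large enough.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{local}}\label{s6}

We first combine the last two sections.

\begin{proposition}\label{key}
Let $u,u'$ be smooth solutions of \eqref{mkp} on an interval $J$, bounded by $R$ in $\E$. Let $v$ be a smooth real solution of \eqref{lineq} on $J$, with zero $x$-mean and $V=V[u,u']$. Then
\[\|v(t)\|_{-1/2}\le2e^{C_R|t-t_0|}\|v(t_0)\|_{-1/2},\qquad t,t_0\in J .\]
In particular this holds for $v=u-u'$ and for $v=\partial_tu$.
\end{proposition}
\begin{proof}
Let $J'\subset J$ be a compact interval containing $t_0$, and let $Y=\sup_{J'}\|v\|_{-1/2}$. By \eqref{id} and Propositions~\ref{energy} and~\ref{short},
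\[Y^2\le\|v(t_0)\|_{-1/2}^2+C_R\big(Q_0^2|J'|+Q_0^{-3/8}\big)Y^2 .\]
Choose $Q_0$ large and then $|J'|$ small, both depending only on $R$. This gives $Y\le2\|v(t_0)\|_{-1/2}$, and we iterate.
\end{proof}

\subsection{Smooth solutions}
Let $\rho(k)=|\xi|+|\eta|^{1/2}$ and $\|u\|_{(r)}=\|\rho^r\hat u\|_{\ell^2}$. For $r\ge1$, smooth solutions satisfy
\begin{equation}\label{classical}
\Big|\frac d{dt}\|u\|_{(r)}^2\Big|\lesssim_r(1+\|\hat u\|_{\ell^1})\,\|\rho\hat u\|_{\ell^1}\|u\|_{(r)}^2 .
\end{equation}
Indeed, after symmetrization the multiplier is $\sum_i\xi_i\rho_i^{2r}$, for three or four frequencies with sum zero. Order them so that $\rho_1\ge\rho_2\ge\cdots$. Since $\rho$ is subadditive, $\rho_1\sim\rho_2$ and $|\xi_1+\xi_2|+\rho_1-\rho_2\lesssim\rho_3$. So the multiplier is $O(\rho_1^r\rho_2^r\rho_3)$, and Young's inequality gives \eqref{classical}.

Since $\|\rho\hat u\|_{\ell^1}\lesssim\|u\|_{(4)}$, the classical energy method (compare \cite{IN}) gives a unique maximal smooth solution for each $u_0\in\E^\infty$. It continues as long as $\|u\|_{(4)}$ stays bounded.

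Suppose that $\|u(t)\|_\E\le R$ on a bounded interval $[0,T)$; negative times are treated in the same way. Splitting at $|\xi|=\Lambda\ge1$ gives $\|\hat u\|_{\ell^1}\lesssim\Lambda^{1/2}R+\Lambda^{-1}\|u\|_{\mathbf Z}$. With $\Lambda=(1+\|u\|_{\mathbf Z})^{2/3}$, we obtain
\[\|\partial_xf(u)\|_{-1/2}\lesssim(1+\|\hat u\|_{\ell^1})^2R\lesssim_R(1+\|u\|_{\mathbf Z})^{2/3}.\]
By the equation, $1+\|u\|_{\mathbf Z}\sim_R1+\|\partial_tu\|_{-1/2}$. Proposition~\ref{key} for $v=\partial_tu$ now proves \eqref{growth} on $[0,T)$.

Next, $|\xi|^{1/2}w^2\gtrsim\rho^{5/2}$, and there are $O(N^3)$ frequencies with $\rho\sim N$. So each dyadic shell contributes $O(\min(\|u\|_{\mathbf Z},N^{-3/2}\|u\|_{(4)}))$ to $\|\rho\hat u\|_{\ell^1}$. As in \cite{BG}, it follows that
\[\|\rho\hat u\|_{\ell^1}\lesssim1+\|u\|_{\mathbf Z}\log(2+\|u\|_{(4)}).\]
By \eqref{classical} and Gronwall's lemma, $\log(2+\|u\|_{(4)})$ is bounded on $[0,T)$. Hence $u$ extends past $T$. This proves the last assertion of Theorem~\ref{local}.

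\subsection{Bounds in the energy space}\label{s62}
We have $\sum_{\xi\ne0}\sum_\eta w^{-4}<\infty$. By the Hausdorff--Young and H\"older inequalities, for every $\delta>0$,
\begin{equation}\label{L4}
\|h\|_{L^4}\le\delta\|h\|_\E+C_\delta\|h\|_{H^{-3}} .
\end{equation}
Let $u$ be a smooth solution with $\|u_0\|_\E\le R$.

If $\beta<0$, then $\|u\|_\E^2\le2\mathcal E(u)+C\mathcal M(u)\le C_R$. So $u$ is global, and Theorem~\ref{main}(a) is proved.

For any $\beta$, we have $2\mathcal E(u)=\|u\|_\E^2+O(\|u\|_\E^3+\|u\|_\E^4)$. If $R$ is small, a continuity argument gives $\|u(t)\|_\E\le2R$, and $u$ is again global.

For arbitrary $\beta$ and $R$, the equation gives $\|u(t)-u_0\|_{H^{-3}}\le C_R|t|$ as long as $\|u\|_\E\le2R$. By \eqref{L4}, $\|u(t)-u_0\|_{L^4}$ then tends to $0$ with $t$, uniformly in $u$. Conservation of $\mathcal E$ gives $\|u(t)\|_\E^2\le2R^2$ for $|t|\le T(R)$. By continuity, $u$ exists on $[-T(R),T(R)]$ and is bounded there by $2R$.

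\subsection{Extension of the flow}
Let $R$ and $T$ be as in either theorem. By Section~\ref{s62}, there are $R',R''$ with the following property. Smooth data of norm at most $R$ give solutions on $[-T,T]$ bounded by $R'$ in $\E$, and smooth data of norm at most $R'$ give solutions bounded by $R''$. In the global cases, $R'$ and $R''$ do not depend on $T$.

Let $\|u_0\|_\E\le R$, and let $u^n$ be the solutions whose data are the Fourier truncations of $u_0$. By Proposition~\ref{key}, they form a Cauchy sequence for $\|\cdot\|_{-1/2}$, uniformly on $[-T,T]$. By \eqref{L4}, they converge in $C([-T,T],L^4)$ to a function $u$ bounded by $R'$ in $\E$. This limit solves \eqref{mkp} and conserves $\mathcal M$. It agrees with the smooth solution if $u_0\in\E^\infty$, and \eqref{lip} passes to the limit. Weak lower semicontinuity gives $\mathcal E(u(t))\le\mathcal E(u_0)$.

Fix $t$, and repeat the construction from time $t$, using the truncations of $u(t)$. At time $t$, the new approximations differ from $u^n$ by $o(1)$ in $\|\cdot\|_{-1/2}$. By Proposition~\ref{key}, their values at time $0$ converge to $u_0$. Hence $\mathcal E(u_0)\le\mathcal E(u(t))$, and $\mathcal E$ is conserved.

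Finally, let $t_n\to t$ in $[-T,T]$, and let $u_{0,n}\to u_0$ in the ball of radius $R$ of $\E$. Let $u_n$ be the corresponding solutions. By \eqref{lip} and \eqref{L4}, $u_n(t_n)\to u(t)$ in $L^4$ and weakly in $\E$. Moreover,
\[\mathcal E(u_n(t_n))=\mathcal E(u_{0,n})\to\mathcal E(u_0)=\mathcal E(u(t)).\]
So the $\E$ norms converge, and $u_n(t_n)\to u(t)$ strongly in $\E$. Thus $(t,u_0)\mapsto u(t)$ is jointly continuous, and $u_0\mapsto u$ is continuous with values in $C([-T,T],\E)$. The extension is unique because $\E^\infty$ is dense in $\E$. This completes the proof of Theorems~\ref{main} and~\ref{local}.\qed

\end{document}
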